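\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{const}[subsection]{Construction}

\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ol}{\overline}
\newcommand{\Var}{\mathrm{Var}}
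\newcommand{\Burn}{\mathrm{Burn}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\bir}{\mathrm{bir}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\divi}{div}

\begin{document}
\title{Birational nearby cycles and local uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct the birational nearby cycles map over an excellent DVR of any characteristic, assuming only local uniformization. Hence local uniformization implies that birational types, and in particular rationality and stable rationality, specialize in smooth proper families in positive and mixed characteristic. It also implies that the class of a smooth proper variety modulo the affine line determines its stable birational type. We use neither resolution of singularities nor weak factorization. Their role is played by a wall-crossing formula for log discrepancy functions.
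\end{abstract}
\maketitle

\section{Introduction}

In this introduction, $\cO_K$ is an excellent DVR, $K$ is its fraction field, and $k$ is its residue field.
There are several ways to record the limit of a $K$-variety at $\Spec(k)$.
Ayoub's nearby cycles functor \cite{Ayo} gives a motive.
The motivic reduction map of Nicaise-Shinder \cite{NS} gives a class in the Grothendieck ring $\bK(\Var_k)$.
The specialization map of Kontsevich-Tschinkel \cite{KT} gives an element of the free abelian group $\Burn_n(k)$ on the birational types of $n$-dimensional varieties.
In equal characteristic $0$, the last two maps prove that stable rationality and rationality specialize in smooth proper families.

\

Park \cite{Park} introduced log motivic nearby cycles in order to go beyond equal characteristic $0$.
He proved that the motive of the boundary of a log smooth model depends only on the generic fiber, assuming absolute purity in mixed characteristic.
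Motives are too coarse to decide rationality, and the analogous independence statement for birational types has a different nature.
Its proof in \cite{KT}, like those in \cite{NS} and \cite{LL}, uses resolution of singularities to produce models and weak factorization to compare them.
The proofs of weak factorization in \cite{AKMW} and \cite{AT} need more than the existence of resolutions, since they resolve a birational cobordism in a functorial way.

\

We show that both global inputs can be replaced by a local one.
Let $B$ be the spectrum of a field or of an excellent DVR.
A \emph{$B$-field} is a field essentially of finite type over $B$.
We say that it \emph{satisfies local uniformization} if, along each of its valuations over $B$, any finite set of functions becomes monomial in some regular local ring, see Definition \ref{cone.2}.
We impose no condition on exceptional loci and no compatibility between different valuations.

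An \emph{snc model} is a regular integral proper flat $\cO_K$-scheme whose reduced special fiber is a strict normal crossing divisor.

\begin{thm}[See Theorem \ref{nearby.3}]
\label{intro.1}
Assume that the $\Spec(\cO_K)$-fields of dimension $\leq n+1$ satisfy local uniformization.
Then there is a homomorphism
\[
\Psi^\bir\colon \Burn_n(K)\to \Burn_n(k)
\]
such that for every snc model $X$ of relative dimension $n$, we have
\[
\Psi^\bir([X_K])=\sum_Z (-1)^{\codim Z-1}[Z\times \P^{\codim Z-1}].
\]
Here $Z$ runs over the strata of the special fiber, and the codimension is taken in $X$.
\end{thm}

The construction applies to every $K$-variety, whether or not it has an snc model.
For smooth models, we obtain the following.

\begin{thm}[See Theorem \ref{nearby.4}]
\label{intro.2}
Under the same assumption, let $X$ and $Y$ be smooth proper $\cO_K$-schemes with connected fibers of dimension $n$.
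If $X_K$ and $Y_K$ are birational, then so are $X_k$ and $Y_k$.
In particular, $X_k$ is rational if $X_K$ is rational.
\end{thm}

The same method yields the invariant of Larsen-Lunts \cite{LL}.

\begin{thm}[See Theorem \ref{stable.3}]
\label{intro.3}
Let $k$ be a field such that every $\Spec(k)$-field satisfies local uniformization.
Then there is an additive map
\[
\lambda\colon \bK(\Var_k)\to \Z[\SB_k]
\]
that vanishes on the multiples of $[\A^1]$ and sends every regular proper integral variety to its stable birational type.
\end{thm}

We do not prove local uniformization.
It is known in residue characteristic $0$ \cite{Zar}, \cite{Hir} and in dimension $\leq 3$ \cite{CP}, \cite{CJS}, and it reduces to valuations of rank one \cite{NoSp}.
Outside the known cases, the above theorems are conditional.
We do not use the recently announced proofs of resolution \cite{Hu}, \cite{Tian}.
Even in characteristic $0$, our argument seems to be new.

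\

Let us explain the method.
Given an snc pair $(X,D)$ proper over $B$ and real numbers $a_j$ attached to the components of $D$, form the alternating sum of the strata that lie only on components with $a_j<0$.
We view this sum as an index $I(F,f)$ of a log discrepancy function $f$ on the valuations of the function field $F$.
When $f$ varies, the index jumps by indices of fields of smaller dimension.
Without a global model, we use this wall-crossing rule as an inductive definition.
Local uniformization ensures that there are only finitely many walls.
The rule is consistent because the functions $f$ vanishing on a given cone form an affine space, which is connected.
See Theorem \ref{index.1} for the precise statement.

Several ingredients come from earlier work.
Monomial valuations and weight functions are those of Jonsson-Musta\c{t}\u{a} \cite{JM} and Musta\c{t}\u{a}-Nicaise \cite{MN}.
Lemma \ref{cone.6} refines Abhyankar's proof \cite{Abh} that exceptional divisors over a regular scheme are ruled.
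Thuillier \cite{Thu} used spaces of valuations to avoid weak factorization for the homotopy type of the dual complex, which forgets the function fields of the strata.
Birational types have been combined with volume forms in \cite{CLKT} and with log discrepancies in \cite{BLSZ}.
The wall-crossing rule is modeled on the Morse theory of constructible functions \cite[Chapter IX]{KS}.

\subsection*{Notation and conventions}

A variety over a field is a reduced separated scheme of finite type.
If a $B$-field $F$ lies over $b\in B$, then its \emph{dimension} is $\mathrm{trdeg}(F/k(b))+\dim\ol{\{b\}}$.
Hence a local ring of dimension $r$, essentially of finite type over $B$ with fraction field $F$, has a residue field of dimension $\dim F-r$.
Signs of volume forms never matter and are ignored.

\

\begin{tabular}{l|l}
$B$ & the spectrum of a field or of an excellent DVR
\\
$\Burn_n(k)$ & the free abelian group on the isomorphism classes of finitely
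\\
& generated extensions of $k$ of transcendence degree $n$
\\
$\SB_k$ & the set of stable birational types of integral $k$-varieties
\\
$\omega_\cO$ & the determinant of the cotangent complex over $B$ of a
\\
& regular ring $\cO$ essentially of finite type over $B$
\end{tabular}

\section{Cones of valuations}

In this section, $F$ is a fixed $B$-field.
All valuation rings of $F$ are assumed to be $\cO_B$-algebras.

\begin{df}
\label{cone.1}
A \emph{prime divisor} $E$ of $F$ is a DVR $\cO_E$ essentially of finite type over $B$ with fraction field $F$.
We write $\ord_E$ for its valuation and $k(E)$ for its residue field.
Let $Q(F)$ consist of the trivial valuation $0$ and the positive rational multiples of the valuations $\ord_E$.

A \emph{chart} $(\cO;x_1,\ldots,x_s)$ is a regular local ring $\cO$ essentially of finite type over $B$ with fraction field $F$, together with a part of a regular system of parameters.
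Its \emph{boundary} is the divisor of $x_1\cdots x_s$.
It is \emph{full} if $s=\dim\cO$.
An element of $F^*$ is \emph{monomial} if it is a unit of $\cO$ times a product of integer powers of the $x_i$.

An \emph{snc pair} $(U,D)$ is a regular integral separated $B$-scheme $U$ of finite type with function field $F$, together with a strict normal crossing divisor $D$.
Each point of $U$ gives a chart.
By excellence, every chart arises in this way.
\end{df}

\begin{df}
\label{cone.2}
We say that $F$ \emph{satisfies local uniformization} if the following holds.
For every valuation ring $V$ of $F$ and every finite subset $G$ of $V-\{0\}$, there is a chart dominated by $V$ that contains $G$ and in which every element of $G$ is monomial.
Compare the weak embedded local uniformization of \cite{NoSp}.
\end{df}

\begin{df}
\label{cone.3}
For a nonzero element $\omega$ of the $F$-line $\omega_F$, define $A_\omega\colon Q(F)\to\Q$ by
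\[
A_\omega(c\cdot\ord_E):=c\,(1+\ord_E\omega),
\]
where the order is taken with respect to $\omega_{\cO_E}$.
We have $A_{g\omega}(v)=A_\omega(v)+v(g)$ for $g\in F^*$.

A \emph{log generator} of a chart is a generator $\theta$ of $(x_1\cdots x_s)^{-1}\omega_\cO$.
By adjunction, $\theta$ has a \emph{residue} along $x_1$, which is a log generator of $(\cO/x_1;x_2,\ldots,x_s)$.
If the chart is full with residue field $\kappa$, then the iterated residue is denoted by $\ol{\theta}\in\omega_\kappa$.
\end{df}

\begin{const}
\label{cone.4}
We recall some facts from \cite[\S 3.1]{JM}, \cite[\S 2.4]{MN}, and \cite[\S 10]{Kato}.
Let $(\cO;x_1,\ldots,x_r)$ be a full chart with residue field $\kappa$.
For $b\in\Q_{\geq 0}^r$, there is a valuation $v_b\in Q(F)$ such that $\{g\in\cO:v_b(g)\geq c\}$ is the ideal generated by the $x^m$ with $\langle b,m\rangle\geq c$.
If every entry of $b$ is positive, then the associated graded ring is $\kappa[x_1,\ldots,x_r]$.

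A \emph{cone} is a parametrized set $\{v_b\}_b$ of this form, up to permutation of the coordinates.
We do not fix its chart.
Its faces are cones, obtained by localizing $\cO$.
Its \emph{interior} is the locus where every entry of $b$ is positive.
We identify its rays with prime divisors.
The \emph{skeleton} of an snc pair is the union of the cones of the charts at the generic points of its strata.

Let $b_1,\ldots,b_r$ be a basis of $\Z^r$ with $b_1,\ldots,b_j\in\N^r$, and let $y_1,\ldots,y_r$ be the dual Laurent monomials in the $x_i$.
The ring
\[
\cO':=\cO[y_1,\ldots,y_j,y_{j+1}^{\pm 1},\ldots,y_r^{\pm 1}]
\]
is defined over $\cO$ by the $r$ equations $x_i=\prod_l y_l^{b_{l,i}}$.
It is regular, and $y_1\cdots y_j$ defines a strict normal crossing divisor.
The locus $y_1=\cdots=y_j=0$ is irreducible.
Its generic point gives a full chart, which we call a \emph{toric chart}.
The cone of this chart is the unimodular subcone spanned by $b_1,\ldots,b_j$.

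Every nonzero $g\in\cO$ lies in an ideal generated by finitely many $x^m$ such that $v_b(g)=\min_m\langle b,m\rangle$.
Hence for $g\in F^*$, there is a rational polyhedral subdivision of the cone such that $g$ is monomial in the toric chart of every unimodular cone contained in one of its cells.
\end{const}

\begin{lem}
\label{cone.5}
In \textup{Construction \ref{cone.4}}, let $\theta$ be a log generator of $\cO$.
\begin{enumerate}
\item[\textup{(1)}]
The form $\theta$ is a log generator at every point of $\Spec(\cO')$.
Hence $A_\theta$ vanishes on the cone.
\item[\textup{(2)}]
Assume that $j=r$ and that every entry of $b_1$ is positive.
Then $\cO'/y_1=\kappa[y_2,\ldots,y_r]$, and the residue of $\theta$ along $y_1$ is $\ol{\theta}\wedge\dlog y_2\wedge\cdots\wedge\dlog y_r$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $e_i:=x_i-\prod_l Y_l^{b_{l,i}}$, where the $Y_l$ are variables.
The Jacobian determinant of $e$ with respect to $Y$ has image $\pm\prod x_i/\prod y_l$ in $\cO'$.
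Hence $\omega_{\cO'}$ is generated by $(\prod y_l/\prod x_i)\,\omega_\cO$, which proves (1).

In (2), each $e_i$ is congruent to $x_i$ modulo $Y_1$, which gives the description of $\cO'/y_1$.
By (1), the residue of $\theta$ is a log generator on all of $\A_\kappa^{r-1}$.
So it equals $\eta\wedge\dlog y_2\wedge\cdots\wedge\dlog y_r$, where $\eta\in\omega_\kappa$ is the iterated residue of $\theta$ at the origin.
The origin is cut out in $\cO[Y]$ by the sequence $(e,Y)$ and also by the sequence $(x,Y)$.
These differ by a unipotent matrix, so $\eta=\ol{\theta}$.
\end{proof}

Every primitive vector with positive entries occurs as $b_1$ in Lemma \ref{cone.5}(2).
Indeed, complete it to a basis, and add a large multiple of it to the other vectors.

\begin{lem}
\label{cone.6}
Let $(\cO;x_1,\ldots,x_s)$ be a chart with a log generator $\theta$, and assume that $v\in Q(F)$ dominates $\cO$.
Then one of the following holds.
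\begin{enumerate}
\item[\textup{(1)}]
The chart is full, and $v$ is in the interior of its cone.
\item[\textup{(2)}]
The valuation $v$ is in the interior of the cone of a full chart $(\cO';y_1,\ldots,y_e)$ dominating $\cO$.
The $x_i$ are monomial in $y_1,\ldots,y_{e-1}$, and $\theta=y^a\theta'$ for a log generator $\theta'$ and some $a\in\N^e$ with $a_e=1$.
\end{enumerate}
We have $A_\theta(v)=0$ in the first case and $A_\theta(v)>0$ in the second case.
\end{lem}
\begin{proof}
We may assume $v=\ord_E$.
Let $\cO=\cO_0\subset\cO_1\subset\cdots$ be the local rings at the centers of $v$ on the successive blow-ups of closed points.
If $g/g'\in\cO_E$ with $g,g'\in\cO_i$ and $g'$ is not a unit, then both $g$ and $g'$ are divisible in $\cO_{i+1}$ by the equation of the exceptional divisor.
Dividing lowers $v(g')$, so $\bigcup_i\cO_i=\cO_E$.
Since $\cO_E$ is essentially of finite type, there is a first index $m$ with $\cO_m=\cO_E$.

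For $i<m$, give $\cO_{i+1}$ the boundary consisting of the exceptional divisor and the strict transform of the boundary of $\cO_i$.
Complete the boundary equations of $\cO_i$ to a regular system of parameters.
Applying Lemma \ref{cone.5}(1) to this system shows that a log generator of $\cO_i$ is a log generator of $\cO_{i+1}$ times a nonnegative power of the exceptional equation.

If $\cO_{i+1}$ is full, then its closed point is the generic point of a coordinate subspace of the exceptional divisor.
Hence $\cO_{i+1}$ is a toric chart of the completed system on $\cO_i$.
If every $\cO_i$ is full, then descending induction gives (1).
Otherwise, let $i$ be the largest index such that $\cO_i$ is not full, and let $y$ be its completed system, with the boundary equations listed first.
Descending induction shows that $v$ belongs to the cone of $(\cO_i;y)$.
It is in the interior since it dominates $\cO_i$.
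As $y_e$ is not a boundary equation, we get (2).
The last claim follows from Lemma \ref{cone.5}(1).
\end{proof}

\begin{df}
\label{cone.7}
A \emph{fan} is a nonempty finite set $\Sigma$ of cones that is closed under taking faces and whose members have disjoint interiors.
Its \emph{support} $\lvert\Sigma\rvert$ is their union.
For example, the cones of the skeleton of an snc pair form a fan.
\end{df}

\begin{lem}
\label{cone.8}
Let $\sigma_1,\ldots,\sigma_m$ be cones.
\begin{enumerate}
\item[\textup{(1)}]
There is a finite subset $G$ of $F^*$ such that the evaluation map $\bigcup_i\sigma_i\to\Q^G$ is injective.
\item[\textup{(2)}]
There is a fan with support $\bigcup_i\sigma_i$ that subdivides every $\sigma_i$ into unimodular subcones.
We can make it finer than given rational polyhedral subdivisions of the $\sigma_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose affine snc pairs $(U_i,D_i)$ with skeleton $\sigma_i$, global boundary equations $x_{ij}$, and global log generators $\theta_i$.
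Let $G$ contain the $x_{ij}$, the ratios $\theta_i/\theta_{i'}$, and nonzero generators of the $\cO_B$-algebras $\cO(U_i)$.

Suppose that $v\in\sigma_1$ and $v'\in\sigma_2$ agree on $G$.
Then both are centered on $U_1$ and on $U_2$, and $A_{\theta_1}-A_{\theta_2}$ takes the same value at $v$ and $v'$.
By Lemma \ref{cone.6}, this function is $\leq 0$ at $v$ and $\geq 0$ at $v'$.
Hence $A_{\theta_1}(v')=0$, and the same lemma gives $v'\in\sigma_1$.
Since $v$ and $v'$ agree on the $x_{1j}$, they are equal.
This proves (1).

On each cell of a suitable subdivision of $\sigma_i$, the evaluation map is the graph of an integral linear map.
Choose a unimodular fan in $\Q^G$ such that the image of every such cell is a union of cones.
The cones in these images give the fan in (2).
\end{proof}

\begin{const}
\label{cone.9}
Let $\tau$ be a cone with a chart $(\cO;x_1,\ldots,x_r)$, and let $E$ be the ray $x_1=0$.
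Then $(\cO/x_1;x_2,\ldots,x_r)$ is a full chart of $k(E)$.
We denote its cone by $\tau/E$.
For $w\in\tau/E$ with weights $b$ and for $c\in\Q$, let $v_\epsilon\in\tau$ have weights $(1+\epsilon c,\epsilon b)$, where $\epsilon>0$ is small and rational.
We call $v_\epsilon$ a \emph{path in the direction $w$}.
For each $g\in\cO_E^*$ with residue $\ol{g}$, we have
\begin{equation}
\label{cone.9.1}
v_\epsilon(g)=\epsilon\,w(\ol{g})
\end{equation}
for all small $\epsilon$.
Indeed, we may assume $g\in\cO$, and the ideal $\{v_\epsilon\geq\delta\}$ contains $x_1$ for $\delta\leq 1/2$.
In particular, $\tau/E$ does not depend on the chart.
\end{const}

\begin{lem}
\label{cone.10}
Let $E$ be a prime divisor of $F$.
\begin{enumerate}
\item[\textup{(1)}]
If $E$ is a ray of a fan $\Sigma$, then the cones $\tau/E$ for $E\subset\tau\in\Sigma$ are distinct and form a fan $\Sigma/E$.
\item[\textup{(2)}]
In \textup{(1)}, let $\tau'$ be a cone with ray $E$ whose interior lies in $\lvert\Sigma\rvert$.
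Then the interior of $\tau'/E$ lies in $\lvert\Sigma/E\rvert$.
\item[\textup{(3)}]
If $F$ satisfies local uniformization, then every prime divisor of $k(E)$ is $\tau'/E$ for some $2$-dimensional cone $\tau'$ with ray $E$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $w$ is in the interiors of $\tau/E$ and $\tau'/E$.
Take paths $v_\epsilon$ in $\tau$ and $v'_\epsilon$ in $\tau'$ in the direction $w$, and choose the constants $c$ so that they agree on a uniformizer of $E$.
By \eqref{cone.9.1}, they agree on any given finite subset of $F^*$ for small $\epsilon$.
Lemma \ref{cone.8}(1) gives $v_\epsilon=v'_\epsilon$.
This point is interior to both cones, so $\tau=\tau'$.

(2) Let $v_\epsilon$ be a path in $\tau'$ in an interior direction $w$.
Apply Lemma \ref{cone.8}(2) to $\Sigma$ and $\tau'$.
An initial segment of the path is then a line segment starting at $\ord_E$ in some $\tau\in\Sigma$.
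Hence it is also a path in $\tau$, and \eqref{cone.9.1} shows $w\in\tau/E$.

(3) Let $w$ be the prime divisor, and let $V\subset\cO_E$ be the preimage of $\cO_w$.
Write $\cO_E$ and $\cO_w$ as localizations of finitely generated $\cO_B$-algebras.
Let $G\subset V$ consist of a uniformizer $x$ of $E$, a lift $y$ of a uniformizer of $w$, lifts of the nonzero generators for $\cO_w$, and the nonzero generators for $\cO_E$.
Here we replace a generator not in $V$, which is a unit of $\cO_E$, by its inverse.

Take a chart $\cO$ as in Definition \ref{cone.2}, and let $\mathfrak{p}$ be the center of $E$.
By the choice of $G$, we have $\cO_{\mathfrak{p}}=\cO_E$ and $\cO/\mathfrak{p}=\cO_w$, so $\dim\cO=2$.
Since $x$ and $y$ are monomial, the boundary consists of $\mathfrak{p}$ and one more component.
The cone of this chart has the required property.
\end{proof}

\section{Weight functions}

In this section, $F$ is a $B$-field satisfying local uniformization.

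\begin{df}
\label{weight.1}
A \emph{model function} is a function on $Q(F)$ of the form
\[
h(v)=\sum_i c_i\,v(\cD_i).
\]
Here $c_i\in\R$, the $\cD_i$ are finitely many Cartier divisors on an integral proper $B$-scheme $\cY$ with $k(\cY)\subset F$, and $v(\cD_i)$ is the value of a local equation at the center of $v$.
A \emph{weight function} is a function $f=A_\omega+h$ with $0\neq\omega\in\omega_F$ and $h$ a model function.
\end{df}

The model functions form a real vector space.
It contains $v\mapsto v(g)$ and $v\mapsto\lvert v(g)\rvert$ for $g\in F^*$, as we see by mapping to $\P^1_B$.
We denote these functions by $v(g)$ and $\lvert v(g)\rvert$.
The weight functions form an affine space under this vector space.

The pullback of $\sum c_i\cD_i$ to a normal proper model of $F$ dominating $\cY$ is determined by $h$.
Hence $h$ has a well-defined pullback to any finitely generated extension of $F$, which we also denote by $h$.
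For $f=A_\omega+h$, we obtain a weight function on $F(t)$,
\[
f^t:=A_{\omega\wedge\dlog t}+h.
\]

\begin{df}
\label{weight.2}
A chart $\cO$ is \emph{adapted} to a model function $h$ if $h$ has a presentation as above such that $\Spec(F)\to\cY$ extends to $\Spec(\cO)$ and the pullbacks of the $\cD_i$ are supported on the boundary.
If the pullbacks can be taken to be zero, then we say that $h$ is \emph{trivial on} $\cO$.

The chart is \emph{adapted} to a weight function $f$ if it is adapted to $f-A_\theta$ for a log generator $\theta$.
It is \emph{subadapted} to $f$ if
\begin{equation}
\label{weight.2.1}
f=f'+\sum_i s_i\,v(J_i),
\end{equation}
where the chart is adapted to $f'$, $s_i\geq 0$, and $0\neq J_i\in\cO$.

An snc pair is adapted or subadapted if all its charts are.
A cone is adapted to a set of functions if one of its charts is adapted to all of them.
A fan is adapted if all its cones are.
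\end{df}

We need subadapted charts because Definition \ref{cone.2} does not make Jacobians monomial.
A finite family of snc pairs is called a \emph{covering} if every valuation ring of $F$ has a center on one of them.

\begin{lem}
\label{weight.3}
Let $\cH$ be a finite dimensional affine space of weight functions.
\begin{enumerate}
\item[\textup{(1)}]
The fan in \textup{Lemma \ref{cone.8}(2)} can be chosen adapted to $\cH$.
\item[\textup{(2)}]
There is a covering by snc pairs subadapted to every member of $\cH$.
\item[\textup{(3)}]
There is a weight function $f_0$ such that $f_0\geq 0$ and $f_0^t\geq 0$.
\end{enumerate}
\end{lem}
\begin{proof}
Present all the members of $\cH$ using the same $\omega$, $\cY$, and $\cD_i$.
By Chow's lemma, we may assume that $\cY$ is projective.

(1) Fix a chart of a given cone, with log generator $\theta$.
Consider $\omega/\theta$, local equations of the $\cD_i$ on a finite open cover of $\cY$, and the ratios of the nonzero homogeneous coordinates of $\cY$.
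Subdivide the cone so that all of these become monomial and the valuation of each ratio has constant sign on each cell.
The resulting toric charts map to $\cY$, and they are adapted by Lemma \ref{cone.5}(1).

(2) Let $W$ be a regular affine model of $F$ on which $\omega$ generates $\omega_W$.
Given a valuation ring $V$, choose an affine neighborhood of its center on $\cY$ where the $\cD_i$ are principal.
Local uniformization gives a chart $(\cO;x_1,\ldots,x_s)$ dominated by $V$ that maps to this neighborhood, and in which the equations of the $\cD_i$ and a set of generators of $\cO(W)$ are monomial.
Here we invert an element if it is not in $V$.

Every height one prime $E$ of $\cO$ outside the boundary is centered on $W$.
Lemma \ref{cone.6} gives $A_\omega(\ord_E)>0$, that is, $\ord_E\omega\geq 0$.
Hence $\omega=J(x_1\cdots x_s)^{-N}\theta$ for some $J\in\cO$, integer $N$, and log generator $\theta$.
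So the chart is subadapted, and it spreads out to a subadapted snc pair.
The space of valuation rings is quasi-compact, so finitely many such pairs suffice.

(3) Choose a covering $(U_i,D_i)$ with global log generators $\theta_i$, and put
\[
f_0:=A_\omega+\sum_i\lvert v(\omega/\theta_i)\rvert.
\]
Then $f_0\geq A_{\theta_i}$ for all $i$, so $f_0\geq 0$ by Lemma \ref{cone.6}.
For $f_0^t$, apply the same argument to $U_i\times\P^1$ with the boundary $D_i+0+\infty$.
\end{proof}

\begin{const}
\label{weight.4}
Let $(\cO;x_1,\ldots,x_r)$ be a full chart adapted to $f$, with residue field $\kappa$.
We can write
\begin{equation}
\label{weight.4.1}
f=A_\theta+\sum_j a_j\,v(x_j)+h,
\end{equation}
where $h$ is trivial on $\cO$.
Indeed, if $g=ux^m$ is a local equation of $\cD_i$ at the image of the closed point, then
$v(\cD_i)=v(\cD_i-\divi g)+v(u)+\sum_j m_jv(x_j)$.
In particular, $f(v_b)=\langle a,b\rangle$ is linear on the cone.

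Restrict the divisors presenting $h$ to the closure of the image of the closed point.
This gives a model function $\ol{h}$ on $\kappa$, and we put $\ol{f}:=A_{\ol{\theta}}+\ol{h}$.

The full chart of a prime divisor $E$ is adapted to every weight function.
If $f(\ord_E)=0$, then we write $f_E$ for the resulting weight function $\ol{f}$ on $k(E)$.
We define $h_E$ similarly for a model function $h$ vanishing at $\ord_E$.
\end{const}

\begin{lem}
\label{weight.5}
Assume $f(\ord_E)=0$.
For a path $v_\epsilon$ in a direction $w\in Q(k(E))$, we have $f(v_\epsilon)=\epsilon f_E(w)$ for small $\epsilon$.
Hence $f_E$ depends only on $f$, and $f\geq 0$ implies $f_E\geq 0$.
\end{lem}
\begin{proof}
Write $f=A_\theta+h$ as in \eqref{weight.4.1} for $\cO_E$.
Let $\theta'$ be a log generator of a chart of the cone containing the path.
Then $\theta=u\theta'$ with $u\in\cO_E^*$.
By Lemma \ref{cone.5}(1), $A_{\theta'}$ vanishes on the path, and the function attached to the residue of $\theta'$ vanishes at $w$.
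So \eqref{cone.9.1} for $u$ proves the formula for $A_\theta$.

For $h$, choose an affine neighborhood in $\cY$ of the center of $w$ on which the divisors are principal.
Their equations are units of $\cO_E$.
Applying \eqref{cone.9.1} to generators of this neighborhood shows that $v_\epsilon$ is centered on it for small $\epsilon$, so \eqref{cone.9.1} proves the formula for $h$.
The last sentence follows from Lemma \ref{cone.10}(3).
\end{proof}

\section{The index of a weight function}

In this section, we fix an integer $d\geq 0$ and assume that the $B$-fields of dimension $\leq d$ satisfy local uniformization.
We also fix an abelian group $\cA$ and an $\cA$-valued function $\varphi$ on the isomorphism classes of these fields such that
\[
\varphi(L(t))=\varphi(L)\quad\text{whenever }\dim L(t)<d.
\]

Let $\sigma$ be a face of a cone $\tau$, and let $f$ be a function that is linear on $\tau$.
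We put
\[
e_f(\sigma,\tau):=(-1)^{\dim\tau-\dim\sigma}
\]
if $f$ vanishes on $\sigma$ and is negative on every ray of $\tau$ not in $\sigma$.
Otherwise, we put $e_f(\sigma,\tau):=0$.

\begin{thm}
\label{index.1}
There is a unique way to assign an element $I(F,f)\in\cA$ to every $B$-field $F$ of dimension $\leq d$ and every weight function $f$ so that the functions $\mu_f\colon Q(F)\to\cA$ given by
\[
\mu_f(v):=
\begin{cases}
I(F,f)&\text{if $v=0$,}\\
I(k(E),f_E)&\text{if $v\in\Q_{>0}\cdot\ord_E$ and $f(v)=0$,}\\
0&\text{otherwise}
\end{cases}
\]
have the following properties.
\begin{enumerate}
\item[\textup{(1)}]
If $f\geq 0$, then $I(F,f)=\varphi(F)$.
\item[\textup{(2)}]
The function $\mu_f$ takes a constant value $\mu_f(\tau)$ on the interior of every cone $\tau$ adapted to $f$.
This value is $0$ if $f|_\tau\neq 0$.
If $f|_\tau=0$, then it is $I(\kappa,\ol{f})$ for any choices in \textup{Construction \ref{weight.4}}.
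\item[\textup{(3)}]
If $v$ is centered on an snc pair subadapted to $f$ and is not in its skeleton, then $\mu_f(v)=0$.
\item[\textup{(4)}]
Let $h$ be a model function, and let $\Sigma$ be a fan adapted to $f$ and $h$ such that $\mu_f$ vanishes outside $\lvert\Sigma\rvert$.
If $f$ and $h$ vanish on $\sigma\in\Sigma$, then for all small real $\epsilon>0$,
\[
\mu_{f+\epsilon h}(\sigma)=\sum_{\sigma\subset\tau\in\Sigma}e_h(\sigma,\tau)\,\mu_f(\tau).
\]
\item[\textup{(5)}]
Assume $\dim L(t)<d$, and let $f$ be a weight function on $L$.
For $a>0$, $s_i\geq 0$, and nonzero $P_i\in L[t]$, we have
\[
I(L(t),f^t)=I(L,f),
\qquad
I\Big(L(t),f^t+a\,v(t)+\sum_i s_i\,v(P_i)\Big)=0.
\]
\item[\textup{(6)}]
For every finite dimensional affine space $\cH$ of weight functions, there are a fan $\Sigma$ adapted to $\cH$ and a map $\psi\colon\Sigma\to\cA$ such that for all $f\in\cH$, the function $\mu_f$ vanishes outside $\lvert\Sigma\rvert$ and
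\[
I(F,f)=\sum_{\tau\in\Sigma}e_f(0,\tau)\,\psi(\tau).
\]
\end{enumerate}
\end{thm}

We call $I(F,f)$ the \emph{index} of $f$, and we call (4) the \emph{wall-crossing formula}.
The proof is by induction on $\dim F$.
For the rest of this section, we fix $F$ and assume the theorem in smaller dimensions.
Then $\mu_f$ is already defined on $Q(F)-\{0\}$.

\begin{lem}
\label{index.2}
Let $(\cO;x_1,\ldots,x_r)$ be a full chart subadapted to $f$.
If the function $f'$ in \eqref{weight.2.1} is positive on some ray, then $\mu_f$ vanishes on the interior of the cone.
\end{lem}
\begin{proof}
Write $f'$ as in \eqref{weight.4.1}, where we may assume $a_r>0$.
Let $\ord_E=v_b$ be an interior point with $f(v_b)=0$.
This forces $r\geq 2$.
Put $M:=b^\perp\subset\Z^r$.
The last coordinate is nonzero on $M$, so $M$ has a basis of monomials $t_2,\ldots,t_{r-1},t$ such that $x_r$ does not occur in the $t_l$ and has a positive exponent in $t$.
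By Lemma \ref{cone.5}(2), we have $k(E)=L(t)$ with $L:=\kappa(t_2,\ldots,t_{r-1})$.

Let $m_i\in\N^r$ be an exponent of the initial form of $J_i$ whose last coordinate is minimal.
Then $J_i/x^{m_i}$ is a unit of $\cO_E$ whose residue is a polynomial $P_i\in L[t]$.
The vector $a+\sum_i s_im_i$ lies in $M\otimes\R$ because $f(v_b)=0$, and its last coordinate is positive.
Together with the residue formula in Lemma \ref{cone.5}(2), this gives
\[
f_E=g^t+a'v(t)+\sum_i s_i\,v(P_i)
\]
for some weight function $g$ on $L$ and some $a'>0$.
Hence $I(k(E),f_E)=0$ by (5).
\end{proof}

\begin{lem}
\label{index.3}
Property \textup{(2)} holds for nonzero cones, and property \textup{(3)} holds.
\end{lem}
\begin{proof}
Write $f$ as in \eqref{weight.4.1}.
If $a=0$, then for every interior prime divisor $E$, Lemma \ref{cone.5}(2) shows that $(k(E),f_E)$ is obtained from $(\kappa,\ol{f})$ by applying $(L,g)\mapsto(L(t),g^t)$ several times.
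Hence $\mu_f(\ord_E)=I(\kappa,\ol{f})$ by (5).
If $a\neq 0$, then either some $a_j$ is positive and Lemma \ref{index.2} applies, or $f<0$ on the interior.
This proves (2).

For (3), apply Lemma \ref{cone.6} to the chart at the center of $v$.
We are in its second case.
The new chart is adapted to $f'$, it contains the $J_i$, and $f'$ has value $1$ on the prime divisor $y_e=0$.
Now use Lemma \ref{index.2}.
\end{proof}

\begin{lem}
\label{index.4}
Property \textup{(4)} holds for $\sigma\neq 0$.
\end{lem}
\begin{proof}
Choose a ray $E$ of $\sigma$.
Let $\tau$ be any cone with ray $E$ that is adapted to $f$, and write $f$ as in \eqref{weight.4.1} with $x_1$ the equation of $E$.
Since $a_1=0$, restricting this expression to $E$ shows that $\cO/x_1$ is adapted to $f_E$, with the coefficients $a_2,\ldots,a_r$ and the same $\ol{f}$.
By (2) for $F$ and $k(E)$, we get
\begin{equation}
\label{index.4.1}
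\mu_{f_E}(\tau/E)=\mu_f(\tau).
\end{equation}
The same applies to $f+\epsilon h$.
In particular, $\Sigma/E$ is adapted to $f_E$ and $h_E$.

Let $w$ be a prime divisor of $k(E)$ with $\mu_{f_E}(w)\neq 0$.
Choose $\tau'$ as in Lemma \ref{cone.10}(3).
After subdividing it and keeping the cone next to $E$, we may assume that $\tau'$ is adapted to $f$.
By \eqref{index.4.1}, its interior lies in $\lvert\Sigma\rvert$.
Lemma \ref{cone.10}(2) gives $w\in\lvert\Sigma/E\rvert$.
Hence we can apply (4) to $k(E)$, the fan $\Sigma/E$, and the cone $\sigma/E$.
By \eqref{index.4.1} and Lemma \ref{cone.10}(1), this is the desired formula.
\end{proof}

\begin{lem}
\label{index.5}
For $f$ and $h$ as in \textup{(4)}, a fan $\Sigma$ as in \textup{(4)} exists, and
\[
W(f,h):=\sum_{0\neq\tau\in\Sigma}e_h(0,\tau)\,\mu_f(\tau)
\]
does not depend on it.
\end{lem}
\begin{proof}
For existence, take a subadapted covering, and take an adapted fan supported on the union of its skeleta.
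This works by (3) and Lemma \ref{weight.3}.

For independence, Lemma \ref{cone.8}(2) reduces us to the following claim.
If a cone $\tau$ is subdivided into cones $\tau'$ and $h$ is linear on $\tau$, then $e_h(0,\tau)=\sum e_h(0,\tau')$, where the sum is over the $\tau'$ meeting the interior of $\tau$.
Add a small positive linear function to $h$.
This changes no term, and now $h$ vanishes on no ray.
For every nonzero cone involved, $e_h(0,-)$ is then the compactly supported Euler characteristic of the part of its real interior where $h\leq 0$.
The claim follows from additivity.
\end{proof}

\begin{lem}
\label{index.6}
There is a unique function $I(F,-)$ satisfying \textup{(1)} and the case $\sigma=0$ of \textup{(4)}.
It satisfies \textup{(6)}.
\end{lem}
\begin{proof}
The case $\sigma=0$ of (4) says that
\begin{equation}
\label{index.6.1}
I(F,f+\epsilon h)=I(F,f)+W(f,h)
\end{equation}
for small $\epsilon>0$.
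The difference of two solutions is locally constant on every line, so it is constant.
Let $f_0\geq 0$ be as in Lemma \ref{weight.3}(3).
It follows that there is at most one solution satisfying (1) on any affine space containing $f_0$.
Hence it suffices to construct a solution on each finite dimensional $\cH$ containing $f_0$.

As in Lemma \ref{index.5}, choose a fan $\Sigma$ adapted to $\cH$ outside which $\mu_f$ vanishes for all $f\in\cH$.
We claim that there are elements $\psi(\rho)\in\cA$ for $0\neq\rho\in\Sigma$ such that
\begin{equation}
\label{index.6.2}
\mu_f(\sigma)=\sum_{\rho\supset\sigma}e_f(\sigma,\rho)\,\psi(\rho)
\end{equation}
for all $\sigma\neq 0$ and $f\in\cH$.

Let $h$ be a direction in $\cH$, and assume that $f$ and $h$ vanish on $\sigma$.
For small $\epsilon>0$, we have
\begin{equation}
\label{index.6.3}
e_{f+\epsilon h}(\sigma,\rho)=\sum_{\sigma\subset\tau\subset\rho}e_h(\sigma,\tau)\,e_f(\tau,\rho).
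\end{equation}
Indeed, both sides vanish unless $f\leq 0$ on $\rho$.
In that case, only the face $\tau=\rho\cap\{f=0\}$ contributes on the right, and both sides test whether $h$ is negative on the rays of $\tau$ not in $\sigma$.

We define $\psi(\sigma)$ by descending induction on $\dim\sigma$.
Both sides of \eqref{index.6.2} vanish unless $f$ belongs to the affine space $\cH_\sigma:=\{f\in\cH:f|_\sigma=0\}$.
If $\cH_\sigma$ is empty, then put $\psi(\sigma):=0$.
Otherwise, consider the function
\[
\delta(f):=\mu_f(\sigma)-\sum_{\rho\supsetneq\sigma}e_f(\sigma,\rho)\,\psi(\rho)
\]
on $\cH_\sigma$.
By Lemma \ref{index.4} and \eqref{index.6.3}, we have
\[
\delta(f+\epsilon h)-\delta(f)
=
\sum_{\tau\supsetneq\sigma}e_h(\sigma,\tau)
\Big(\mu_f(\tau)-\sum_{\rho\supset\tau}e_f(\tau,\rho)\,\psi(\rho)\Big).
\]
This is zero by the descending induction.
So $\delta$ is locally constant on every line in $\cH_\sigma$ and hence constant.
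Let $\psi(\sigma)$ be its value.
This proves the claim.

Now put $\psi(0):=\varphi(F)$, and define $I(F,f)$ by the formula in (6).
Property (1) is clear, and \eqref{index.6.1} follows from \eqref{index.6.2} and \eqref{index.6.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index.1}]
It remains to prove (5) when $F=L(t)$ has dimension $<d$.

Choose $f_0$ on $L$ as in Lemma \ref{weight.3}(3).
Take a covering $(U_i,D_i)$ of $L$ subadapted to the line through $f$ and $f_0$, and take an adapted fan $\Sigma$ supported on the union of the skeleta.
The pairs $(U_i\times\P^1,D_i+0+\infty)$ cover $F$.
Their skeleta consist of the Gauss valuations
\begin{equation}
\label{index.1.1}
\sum_l g_lt^l\mapsto\min_l\big(w(g_l)+lc\big)
\end{equation}
with $w\in\lvert\Sigma\rvert$ and $c\in\Q$.
Their union is the support of the fan $\Sigma'$ formed by the cones $\tau\times\{0\}$, $\tau\times\Q_{\geq 0}$, and $\tau\times\Q_{\leq 0}$ for $\tau\in\Sigma$.
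By (3), we can use $\Sigma'$ in the wall-crossing formula at $g^t$ for every $g$ on the line.

Let $h:=\pm(f-f_0)$.
Only the cones $\tau\times\{0\}$ contribute to $W(g^t,h)$.
For $\tau\neq 0$, we have $\mu_{g^t}(\tau\times\{0\})=\mu_g(\tau)$ by (2) and by (5) in smaller dimension.
Hence $W(g^t,h)=W(g,h)$, so $I(F,g^t)-I(L,g)$ is constant on the line.
It vanishes at $f_0$ by (1).
This proves the first equality in (5).

For the second equality, let $\cF$ be the convex set of all functions
\[
u=g^t+a\,v(t)+\sum_i s_i\,v(P_i)
\]
as in (5), with $g$ arbitrary.
We claim that $\mu_u(v)=0$ for all $u\in\cF$ and $v\neq 0$.

Choose the $(U_i,D_i)$ subadapted to $g$ and such that the nonzero coefficients of the polynomials are monomial.
Then the above pairs $U_i\times\P^1$ are subadapted to $u$.
By (3), we may assume that $v$ has the form \eqref{index.1.1}.
If $w=0$, then $u(v)$ has the sign of $c$, so $\mu_u(v)=0$.
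Otherwise, let $\pi$ be a uniformizer of $w$.
Replacing $t$ by $\pi^Nt$ preserves $\cF$, so we may assume $c>0$.
Then $v$ is in the interior of the cone of $(\cO_w[t]_{(\pi,t)};\pi,t)$.
After multiplying the $P_i$ by powers of $\pi$, we see that this chart is subadapted to $u$, with adapted part equal to $a>0$ on the ray $t=0$.
Lemma \ref{index.2} proves the claim.

By \eqref{index.6.1}, the index is constant on $\cF$.
We compute it at $f_0^t+\epsilon\,v(t)$.
The only cone of $\Sigma'$ contributing to $W(f_0^t,v(t))$ is the ray $t=\infty$.
Hence the index is
\[
I(F,f_0^t)-I(L,f_0)=\varphi(L(t))-\varphi(L)=0.
\qedhere
\]
\end{proof}

\section{Birational nearby cycles}

For the first two results of this section, we keep $d$ and $\varphi$ as above, and $F$ is a $B$-field of dimension $\leq d$.

\begin{prop}
\label{nearby.1}
Let $h\geq 0$ be a model function, and let $f$ be a weight function that is nonnegative on $\{h=0\}$.
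Then $I(F,f-ch)$ is independent of $c$ for $c\gg 0$.
Its value $I_\infty(F,h)$ depends only on $F$ and the set $\{h>0\}$.
If $\dim F(t)<d$, then $I_\infty(F(t),h)=I_\infty(F,h)$.
\end{prop}
\begin{proof}
Let $(f',h')$ be another pair with $\{h'>0\}=\{h>0\}$.
Apply Theorem \ref{index.1}(6) to an affine space containing all the $f-ch$ and $f'-ch'$.
For $c\gg 0$, each of these functions is negative exactly on the rays of $\Sigma$ where $h>0$.
So their indices agree.
For the last claim, take $f=f_0$ from Lemma \ref{weight.3}(3), and use Theorem \ref{index.1}(5).
\end{proof}

Let $(X,D)$ be an snc pair proper over $B$, and let $\cK$ be the divisor of a nonzero rational section $\omega$ of $\omega_X(D)$.
The weight function $A_{X,D}:=A_\omega-v(\cK)$ is locally equal to $A_\theta$ for a log generator $\theta$.
It is nonnegative, it vanishes on the skeleton, and $(X,D)$ is adapted to it.

\begin{prop}
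\label{nearby.2}
Let $D_j$ be the components of $D$, and let $a_j\in\R$.
Then
\[
I\Big(F,A_{X,D}+\sum_j a_j\,v(D_j)\Big)=\sum_Z(-1)^{\codim Z}\varphi(k(Z)),
\]
where $Z$ runs over the strata, including $X$, such that $a_j<0$ whenever $Z\subset D_j$.
\end{prop}
\begin{proof}
Put $f:=A_{X,D}$ and $h:=\sum_j a_jv(D_j)$.
Every valuation is centered on $X$.
By Theorem \ref{index.1}(3), we can use the fan of the skeleton in the wall-crossing formula at every $f+sh$.
For $s>0$, a cone on which $f+sh$ vanishes is a cone on which $h$ vanishes, so $W(f+sh,\pm h)=0$.
Hence the index is constant for $s>0$, and it equals $\sum_\tau e_h(0,\tau)\mu_f(\tau)$.

Let $E$ be a prime divisor interior to the cone $\tau$ of a stratum $Z\neq X$.
Lemma \ref{weight.5} gives $f_E\geq 0$, so $\mu_f(\tau)=\varphi(k(E))$.
This equals $\varphi(k(Z))$ since $k(E)$ is purely transcendental over $k(Z)$.
\end{proof}

From now on in this section, $B=\Spec(\cO_K)$ for an excellent DVR $\cO_K$ with uniformizer $\varpi$, fraction field $K$, and residue field $k$.

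\begin{thm}
\label{nearby.3}
Assume that the $B$-fields of dimension $\leq n+1$ satisfy local uniformization.
Then there is a homomorphism $\Psi^\bir\colon\Burn_n(K)\to\Burn_n(k)$ such that
\[
\Psi^\bir([X_K])=\sum_Z(-1)^{\codim Z-1}[Z\times\P^{\codim Z-1}]
\]
for every snc model $X$ of relative dimension $n$, where $Z$ runs over the strata of the special fiber.
\end{thm}
\begin{proof}
Take $d:=n+1$ and $\cA:=\Burn_n(k)$.
If $L$ is an extension of $k$ of dimension $m\leq n$, then put $\varphi(L):=[L(t_1,\ldots,t_{n-m})]$.
For all other $L$, put $\varphi(L):=0$.
This satisfies the condition on $\varphi$.
For an extension $F$ of $K$ of transcendence degree $n$, define
\[
\Psi^\bir([F]):=-I_\infty(F,v(\varpi)).
\]
For an snc model $X$ with reduced special fiber $D$, compute this with $f=A_{X,D}$.
The function $v(\varpi)$ is a combination of the $v(D_j)$ with positive coefficients, so Proposition \ref{nearby.2} gives the formula.
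\end{proof}

\begin{thm}
\label{nearby.4}
Let $X$ and $Y$ be smooth proper $\cO_K$-schemes with connected fibers of dimension $n$.
\begin{enumerate}
\item[\textup{(1)}]
Under the assumption of \textup{Theorem \ref{nearby.3}}, if $X_K$ and $Y_K$ are birational, then so are $X_k$ and $Y_k$.
\item[\textup{(2)}]
Assume that every $B$-field satisfies local uniformization.
If $X_K$ and $Y_K$ are stably birational, then so are $X_k$ and $Y_k$.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), Theorem \ref{nearby.3} gives $[X_k]=\Psi^\bir([X_K])=\Psi^\bir([Y_K])=[Y_k]$ in the free abelian group $\Burn_n(k)$.
For (2), apply (1) to $X\times\P^m$ and $Y\times\P^m$.
\end{proof}

\section{Stable birational types and the Grothendieck ring}

In this section, $B=\Spec(k)$ for a field $k$, and every $B$-field is assumed to satisfy local uniformization.
We let $\varphi(L)\in\Z[\SB_k]$ be the stable birational type of $L$.
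By the uniqueness in Theorem \ref{index.1}, the index is independent of $d$.

\begin{df}
\label{stable.1}
Let $X$ be a regular integral variety.
Choose an integral compactification $\ol{X}$ such that $\ol{X}-X$ is the support of an effective Cartier divisor $\cD$, and put
\[
\lambda(X):=I_\infty(k(X),v(\cD)).
\]
The set $\{v(\cD)>0\}$ consists of the valuations without a center on $X$.
By Proposition \ref{nearby.1}, $\lambda(X)$ is independent of the choices and invariant under proper birational morphisms.
The same proposition shows $\lambda(P)=\lambda(X)$ for the projectivization $P$ of a nonzero vector bundle on $X$.
If $X$ is proper, then $\lambda(X)=\varphi(k(X))$.
\end{df}

\begin{lem}
\label{stable.2}
Let $Z\subsetneq X$ be a regular integral closed subvariety.
Then
\[
\lambda(X)=\lambda(X-Z)+\lambda(Z).
\]
\end{lem}
\begin{proof}
Blowing up $Z$ changes none of the three terms, so we may assume that $Z$ is a divisor.
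Choose a nonzero rational section $\omega$ of $\omega_X(Z)$.
After blowing up $\ol{X}$ without changing $X$, the divisor of $\omega$ extends to a Cartier divisor $\cK$, and $Z$ extends to an effective Cartier divisor $\cZ$.
Put $f:=A_\omega-v(\cK)$.
The pair $(X,Z)$ is adapted to $f$, $v(\cD)$, and $v(\cZ)$.
Moreover, $f$ is nonnegative on the valuations centered on $X$, and $f(\ord_Z)=0$.
For $c\gg 0$, consider
\[
f_s:=f-c\,v(\cD)-s\,v(\cZ),\qquad 0\leq s\leq c.
\]
Its index is $\lambda(X)$ at $s=0$ and $\lambda(X-Z)$ at $s=c$.

Take $\Sigma$ as in Theorem \ref{index.1}(6) for $f+\R v(\cD)+\R v(\cZ)$.
Since $c\gg 0$, every $f_s$ is negative on the rays of $\Sigma$ where $v(\cD)>0$.
Suppose $\mu_{f_s}(\tau)\neq 0$ for a nonzero $\tau\in\Sigma$.
Then $f_s|_\tau=0$, so $v(\cD)$ vanishes on $\tau$, and the valuations in $\tau$ are centered on $X$.
By Theorem \ref{index.1}(3), $\tau$ is the ray of $Z$.
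As $f_s(\ord_Z)=-s$, we also have $s=0$.

Hence the wall-crossing formula gives
\[
\lambda(X-Z)=\lambda(X)-I\big(k(Z),f_Z-c\,v(\cD|_{\ol{Z}})\big),
\]
where $\ol{Z}$ is the closure of $Z$ in $\ol{X}$.
Locally on $Z$, the function $f_Z$ is attached to a generator of $\omega_Z$.
So it is nonnegative on the valuations centered on $Z$, and the last index is $\lambda(Z)$.
\end{proof}

\begin{thm}
\label{stable.3}
The invariant $\lambda$ extends to an additive map $\bK(\Var_k)\to\Z[\SB_k]$ vanishing on the multiples of $[\A^1]$.
Hence two regular proper integral varieties whose classes agree modulo $[\A^1]$ are stably birational.
\end{thm}
\begin{proof}
Suppose that $\lambda$ has been extended additively to the varieties of dimension $<m$.
Let $X$ be regular and integral of dimension $m$, and let $X'$ be a dense open subset.
We can pass from $X$ to $X'$ by removing regular integral closed subvarieties one at a time.
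Lemma \ref{stable.2} gives $\lambda(X)=\lambda(X')+\lambda(X-X')$.

For any variety $X$ of dimension $m$, choose disjoint regular dense open subsets $X_i'$ of its $m$-dimensional components, each open in $X$, and put
\[
\lambda(X):=\sum_i\lambda(X_i')+\lambda\Big(X-\bigcup_iX_i'\Big).
\]
By the previous paragraph, this does not change when the $X_i'$ shrink.
So it is well-defined.
It is additive for a closed subset $Y$ and its complement, since we can choose each $X_i'$ inside $Y$ or disjoint from $Y$.

For regular integral $X$, we have $\lambda(X\times\A^1)=\lambda(X\times\P^1)-\lambda(X)=0$.
Such $X$ generate $\bK(\Var_k)$, which finishes the proof.
\end{proof}

\begin{rmk}
\label{stable.4}
Let $\cO_K$ be an excellent DVR with residue field $k$ such that every $\Spec(\cO_K)$-field satisfies local uniformization.
In the proof of Theorem \ref{nearby.3}, we can let $\varphi$ be the stable birational type on the extensions of $k$ and zero on the extensions of $K$.
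By the last claim of Proposition \ref{nearby.1}, this gives a homomorphism $\Z[\SB_K]\to\Z[\SB_k]$.
Composing with Theorem \ref{stable.3} over $K$, we obtain an additive map
\[
\bK(\Var_K)\to\Z[\SB_k].
\]
It sends the generic fiber of an snc model to $\sum_Z(-1)^{\codim Z-1}[Z]$.
In equal characteristic $0$, this is the motivic reduction map of \cite{NS} modulo $[\A^1]$.
\end{rmk}

\end{document}
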